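\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\DD}{{\mathbf D}}
\newcommand{\ka}{K\"ahler}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The small angle limit]{The small angle limit of conic K\"ahler-Einstein metrics on Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $D$ be a log canonical anticanonical divisor on a Fano manifold, for instance one with simple normal crossings. We prove that the conic \ka-Einstein metrics along $D$, when they exist and are unique, converge after rescaling in the measured Gromov-Hausdorff sense as the cone angle tends to zero. The dimension of the limit is one more than that of the dual complex of $D$. As a measure space the limit is the cone over this complex, and its metric is determined by a non-Archimedean energy functional. For a smooth divisor the collapse, to an interval, is a theorem of Biquard and Guenancia.
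\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Fano manifold of dimension $n$ and let $D\sim_{\mathbb Q}-K_X$ be an effective $\mathbb Q$-divisor. Donaldson's continuity path \cite{Do} is the family of equations
\begin{equation}\label{eq:ke}
\Ric(\omega_\beta)=\beta\omega_\beta+(1-\beta)[D],\qquad \omega_\beta\in c_1(X).
\end{equation}
Its behavior as $\beta$ increases is central to the solution of the Yau-Tian-Donaldson conjecture \cite{CDS,Ti15}. In the opposite direction, interpolation of energy functionals gives solutions for arbitrarily small $\beta$. This was shown by Li-Sun \cite{LiS} and Song-Wang \cite{SW} for smooth divisors, and by Lin-Shen \cite{LS} for simple normal crossing divisors.

If $D$ has a component of coefficient one, the metrics must degenerate as $\beta\to0$, and the problem of describing this end of the path goes back to \cite{Do}. For a smooth divisor $D\in|-K_X|$ it was solved by Biquard-Guenancia \cite{BG}: the metrics $\beta\omega_\beta$ collapse to an interval, and the Tian-Yau metric appears at a much smaller scale. Their proof is a gluing construction based on the Calabi ansatz. When components of $D$ cross, an ansatz is available only in special cases \cite{CL,CTY}. To our knowledge, neither the existence of a limit nor its dimension was known for a general simple normal crossing divisor. We settle both questions for all log canonical divisors.

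Write $X_\beta$ for the metric completion of $(X\setminus D,\beta\omega_\beta)$ with its normalized volume measure. Let $m$ be the largest number of divisors of log discrepancy zero that pass through one point of a log resolution of $(X,D)$. Thus $m-1$ is the dimension of the dual complex.

\begin{theorem}\label{mainthm}
Suppose that $(X,D)$ is log canonical and not klt, and that $(X,(1-\beta_0)D)$ is uniformly K-stable for some $\beta_0\in(0,1]$. Then, as $\beta\to0$, the spaces $X_\beta$ converge in the measured Gromov-Hausdorff sense to a compact metric measure space $(B,d,\mm)$. The essential dimension of $B$ is $m$; that is, the tangent cone at almost every point is $\R^m$.
\end{theorem}

The stability hypothesis amounts to the existence of a unique solution of \eqref{eq:ke} at $\beta_0$ \cite{BBJ}, and it gives a unique solution for all small $\beta$. It holds for every log canonical $D$ if $X$ is \ka-Einstein without holomorphic vector fields, which is the setting of \cite{LS}. In general $\omega_\beta$ is a current with bounded potentials, smooth outside $D$. When $D=\sum c_rD_r$ has simple normal crossings and $c_r\le 1$, it is a conic metric with angle $2\pi(1-(1-\beta)c_r)$ along $D_r$ \cite{JMR,GP}, and $m$ is the largest number of components with $c_r=1$ that meet.

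It follows that $\beta^{1/2}\operatorname{diam}(\omega_\beta)$ has a positive limit, and that each eigenvalue of $\beta\omega_\beta$ converges. If $m=1$ then $B$ is an interval, by the classification in \cite{KL}. This recovers the collapse in \cite{BG} and extends it to singular divisors. A triangle of lines on a cubic surface gives a two-dimensional limit.

Our second theorem identifies $B$. Let $\Sigma$ be the union of the open $m$-dimensional cones in the cone over the dual complex. A point $x\in\Sigma$ defines a monomial valuation $v_x$. We put $A(x)=v_x(D)$ and let $\mu_\infty=e^{-A}dx$ be the probability measure of Lemma \ref{lem:vol}. For a probability measure $\nu$ on $\Sigma$ with bounded density relative to $\mu_\infty$, set
\begin{equation}\label{eq:Einf}
E_\infty(\nu)=\lim_{k\to\infty}\ \sup_{\sigma,\lambda}\Big(\frac1{N}\sum_{j=1}^{N}\lambda_j-\int_\Sigma\max_j\Big(\lambda_j-\frac{v_x(\sigma_j)}k\Big)d\nu(x)\Big).
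\end{equation}
Here $k$ is sufficiently divisible, $(\sigma_j)_{j\le N}$ runs over the bases of $H^0(X,-kK_X)$, and $\lambda\in\R^N$. We shall see that the limit exists. It is a form of the non-Archimedean energy of Boucksom-Jonsson \cite{BJ2}, although we do not use their theory.

\begin{theorem}\label{thm:structure}
There are a function $u$ on $\Sigma$, convex on each cone and with $u-A$ bounded, and a map $\Theta:\Sigma\to B$ with the following properties.
\begin{enumerate}
\item The measure $\nu=e^{-u}dx$ minimizes $\Ent(\,\cdot\,|\mu_\infty)-E_\infty$ among probability measures with bounded density relative to $\mu_\infty$.
\item $\Theta$ is locally H\"older continuous with exponent $1/2$. Modulo null sets it is an isomorphism of measure spaces $(\Sigma,\nu)\to(B,\mm)$.
\item If $G$ is the Green operator of $B$, $f$ is bounded with mean zero, and $h=f\circ\Theta$, then
\begin{equation}\label{eq:green}
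\int_B f\,Gf\,d\mm=\lim_{t\to0}\frac{E_\infty((1+th)\nu)+E_\infty((1-th)\nu)-2E_\infty(\nu)}{t^2}.
\end{equation}
This formula determines the distance of $B$.
\end{enumerate}
\end{theorem}

\begin{remark}
These statements are log Fano analogues of the picture of Kontsevich-Soibelman \cite{KS} for degenerating Calabi-Yau manifolds. We do not prove that $\Theta$ is a homeomorphism onto its image. We also do not prove that $u$ is unique, although $B$ is.
\end{remark}

The proof uses no ansatz and no uniform regularity theory for the Monge-Amp\`ere equation. First we show that the pluricomplex energy converges to $E_\infty$. This follows the strategy of Y.~Li's work on Calabi-Yau degenerations \cite{Li}, with K.~Zhang's uniform quantization estimates \cite{Zh} as the main tool. Next we show that the energy has a second order expansion whose error is uniform under collapse and whose quadratic term is the Green operator. Hence the limit of the volume forms determines the limit of the metrics.

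The remaining difficulty is that, in positive curvature, we do not know that the volume forms converge. We show that they do after a generic small twist of the equation, and that the twist changes the metric space very little. The latter rests on the monotonicity of $I-J$ along Aubin's path \cite{BM}, whose remainder term turns out to bound the Gromov-Hausdorff speed of the path.

\section{Basic setting, the skeleton and uniform properness}

We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $df\wedge d^cf=\frac{\sqrt{-1}}{2\pi}\partial f\wedge\bar\partial f$. To a \ka\ form $\omega$ we attach the Riemannian metric $g=4\pi\omega(\cdot,J\cdot)$. Then $\Delta=\tr_\omega dd^c$ and $|\nabla f|^2=\tr_\omega(df\wedge d^cf)$, and $\Ric(\omega)\ge t\omega$ means $\Ric_g\ge\frac t2g$. Constants $C$ are independent of $\beta$, which is always small.

\subsection*{Limit spaces}
Let $\cR$ be the measured Gromov-Hausdorff closure of the set of closed $2n$-manifolds with $\Ric_g\ge g/4$ and normalized volume. It is compact. We use four standard facts.

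(R1) The formula
$$\DD(B,B')=\inf_\Pi\iint|d(x,y)-d'(x',y')|\,d\Pi(x,x')\,d\Pi(y,y'),$$
where $\Pi$ runs over couplings of the two measures, defines a metric \cite{Me}. It is continuous on $\cR$, so it induces the topology of $\cR$.

(R2) Along a convergent sequence the eigenvalues converge. The normalized eigenfunctions of a fixed index are uniformly Lipschitz and subconverge uniformly \cite{CC2}. Expansion in eigenfunctions gives two consequences. A sequence bounded in $W^{1,2}$ subconverges in $L^2$ to a function in $W^{1,2}$. Also $\langle f,Gf\rangle$ is continuous under $L^2$ convergence, where $G=(-\Delta)^{-1}$ on functions of mean zero.

(R3) A function in $W^{1,2}(B)$ with $|\nabla f|\le1$ almost everywhere has a $1$-Lipschitz representative \cite{AGS}. Hence the Dirichlet form on $L^2(B,\mm)$ determines the distance.

(R4) The essential dimension of $B$ is well defined and equals the rank of its measurable cotangent bundle \cite{CC2,CN}.

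\subsection*{The skeleton}
Fix a Hermitian metric on $-K_X$ with curvature $\omega_0>0$ and a probability volume form $dV$ with Ricci form $\omega_0$. Choose $\rho\le0$ with $dd^c\rho=[D]-\omega_0$, and put
$$\theta_\beta=\beta\omega_0,\qquad M_\beta=\int_Xe^{-(1-\beta)\rho}dV,\qquad \mu^0_\beta=M_\beta^{-1}e^{-(1-\beta)\rho}dV.$$
Let $p:Y\to X$ be a log resolution that is an isomorphism over $X\setminus D$. Write
$$p^*D=\sum d_rE_r,\qquad p^*(K_X+D)=K_Y+\sum b_rE_r,$$
so that $d_r>0$ and $b_r\le1$. Let $s_r$ be a defining section of $E_r$, with a Hermitian norm $|s_r|\le1$, and put $x_r=-\beta\log|s_r|^2$.

A \emph{stratum} is a connected component $Z$ of an intersection $\bigcap_{r\in J_Z}E_r$ of $m$ divisors with $b_r=1$. Distinct strata are disjoint, by the maximality of $m$. We set
$$\Sigma_Z=(0,\infty)^{J_Z},\qquad \Sigma=\bigsqcup_Z\Sigma_Z.$$
For $x\in\Sigma_Z$, let $v_x$ be the monomial valuation along $Z$ with weights $x$. Then $A(x)=\sum_{r\in J_Z}d_rx_r$. Fix disjoint neighborhoods of the strata. On the neighborhood of $Z$ define $\Log_\beta=(x_r)_{r\in J_Z}\in\Sigma_Z$. For a function $F$ on $\Sigma$, we extend $F\circ\Log_\beta$ by zero outside these neighborhoods.

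Let $Z^\circ$ be the complement in $Z$ of the remaining divisors $E_r$; it is connected. Near a point of $Z^\circ$ take holomorphic coordinates $(z,w)$ with $E_r=\{z_r=0\}$ for $r\in J_Z$, and write
$$z_r=\exp(-y_r/2\beta+\sqrt{-1}\vartheta_r).$$
A \emph{box} is a set $Q=\{y\in K,\ \vartheta\in T^m,\ w\in W\}$, where $K\subset\Sigma_Z$ is a compact cube and $W$ is a small closed ball. For small $\beta$ it lies in $X\setminus D$. On $Q$ we have $x=y+O(\beta)$, and the change of variables from $y$ to $x$ has Jacobian $1+o(1)$.

The next lemma is a version of the volume asymptotics in \cite{BJ1}.

\begin{lemma}\label{lem:vol}
We have $M_\beta=(c+o(1))\beta^{-m}$ with $c>0$. On each box,
$$\mu_\beta^0=(1+o(1))\,e^{-A(y)}\varrho(w)\,dy\,d\vartheta\,dw$$
with $\varrho>0$ continuous. Finitely many boxes carry all but an arbitrarily small part of the mass, for all small $\beta$. Moreover $(\Log_\beta)_*\mu^0_\beta$ converges in total variation to a probability measure $\mu_\infty=e^{-A}dx$, where $dx$ is a positive multiple of Lebesgue measure on each $\Sigma_Z$.
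\end{lemma}

\begin{proof}
In coordinates adapted to $\sum E_r$, the measure $e^{-(1-\beta)\rho}dV$ has density $\prod|z_r|^{-2(b_r-\beta d_r)}$ times a positive continuous function that converges uniformly as $\beta\to0$. A variable with $b_r=1$ contributes a constant times $\beta^{-1}e^{-d_ry_r}dy_r\,d\vartheta_r$. A variable with $b_r<1$ contributes a factor dominated by the integrable function $|z_r|^{-2b_r}$. So only neighborhoods of the strata contribute at order $\beta^{-m}$, and the assertions follow by dominated convergence.
\end{proof}

\subsection*{Energy functionals}
For a \ka\ form $\theta$ and a bounded $\theta$-psh function $\varphi$, put $\theta_\varphi=\theta+dd^c\varphi$, $V=\int_X\theta^n$, and
$$\MA(\varphi)=\frac{\theta_\varphi^n}V,\qquad \cE(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n\int_X\varphi\,\theta_\varphi^j\wedge\theta^{n-j}.$$
The functional $\cE$ is concave, with derivative $\MA$. The energy of a probability measure $\nu$ is
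$$E_\theta(\nu)=\sup_\varphi\Big(\cE(\varphi)-\int\varphi\,d\nu\Big)\ge0.$$
The supremum is attained when $\MA(\varphi)=\nu$, and it then equals $(I-J)(\varphi)$. Replacing $\theta$ by a cohomologous \ka\ form changes $E_\theta$ by an affine function of $\nu$. We write $E_\beta=E_{\theta_\beta}=\beta E_{\omega_0}$. The relative entropy $\Ent(\nu|\mu)=\int\log\frac{d\nu}{d\mu}d\nu$ satisfies
\begin{equation}\label{eq:young}
\int f\,d\nu\le\Ent(\nu|\mu)+\log\int e^fd\mu .
\end{equation}

The interpolation used in \cite{LiS,SW,LS} can be made uniform in the angle.

\begin{lemma}\label{lem:proper}
There are $\kappa,\alpha,C>0$ such that, for every probability measure $\mu\le2\mu^0_\beta$ and every bounded $\theta_\beta$-psh function $\varphi$,
\begin{equation}\label{eq:MT}
\int e^{-(1+\kappa)(\varphi-\cE(\varphi))}d\mu\le C,\qquad\int e^{-\alpha(\varphi-\sup\varphi)}d\mu\le C .
\end{equation}
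The second inequality also holds for unbounded $\varphi$, and
$$(1+\kappa)E_\beta\le\Ent(\,\cdot\,|\mu)+C.$$
\end{lemma}

\begin{proof}
Write $\varphi=\beta\phi$ with $\phi$ an $\omega_0$-psh function. By \cite[Theorem 2.2]{Zh}, uniform K-stability gives $\gamma>\beta_0$ such that
$$\int e^{-\gamma(\phi-\cE(\phi))}e^{-(1-\beta_0)\rho}dV\le C.$$
Choose $\kappa$ with $(1+\kappa)\beta_0<\gamma$. Put $t=(1+\kappa)\beta/\gamma$ and define $\beta'$ by $\beta=t\beta_0+(1-t)\beta'$. Then $\beta'$ is comparable to $\beta$. By H\"older's inequality the first integral in \eqref{eq:MT} is at most $2C^tM_{\beta'}^{1-t}/M_\beta$, which is bounded by Lemma \ref{lem:vol}.

For the second integral, argue in the same way with $\beta_0$ replaced by $1$ and $t=\beta/2$, starting from Tian's estimate $\int e^{-\alpha_0(\phi-\sup\phi)}dV\le C$. The last assertion follows from \eqref{eq:young}.
\end{proof}

\section{Approximation procedure and the length of the continuity path}

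As in \cite{Ti15,LS}, we approximate by smooth metrics of positive Ricci curvature. Let $\rho_\epsilon$ be a regularized maximum of $\rho$ and $\log\epsilon$. It is smooth and $\omega_0$-psh, it is constant near $D$, and it equals $\rho$ where $\rho\ge\log\epsilon+1$. Let $\mu_{\beta,\epsilon}$ be the probability measure proportional to $e^{-(1-\beta)\rho_\epsilon}dV$. We take $\epsilon$ so small that $\mu_{\beta,\epsilon}\le2\mu^0_\beta$.

A \emph{twist} is a smooth $\theta_\beta$-psh function $\psi$ with $|\psi|\le1$. For $\tau\in[0,\frac12]$ consider the equation for a $\theta_\beta$-psh function
\begin{equation}\label{eq:twisted}
\MA(\varphi)=e^{-(1-\tau)\varphi-\tau\psi}\mu_{\beta,\epsilon}
\end{equation}
and the functional
\begin{equation}\label{eq:F}
F(\nu)=\Ent(\nu|\mu_{\beta,\epsilon})-(1-\tau)E_\beta(\nu)+\tau\int\psi\,d\nu .
\end{equation}
If $\varphi$ is a solution and $\omega=\theta_\beta+dd^c\varphi$, then
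\begin{equation}\label{eq:ric}
\Ric(\omega)=(1-\tau)\omega+\tau(\theta_\beta+dd^c\psi)+(1-\beta)(\omega_0+dd^c\rho_\epsilon).
\end{equation}
In particular $(X,\omega)$ belongs to $\cR$.

\begin{proposition}\label{prop:C0}
Equation \eqref{eq:twisted} has a unique smooth solution, which depends smoothly on $\tau$. The measure $\mm=\MA(\varphi)$ minimizes $F$. With $C$ independent of $\beta,\epsilon,\tau,\psi$,
$$|\varphi|\le C,\qquad E_\beta(\mm)\le C,\qquad C^{-1}\mu_{\beta,\epsilon}\le\mm\le C\mu_{\beta,\epsilon}.$$
\end{proposition}

\begin{proof}
By Lemma \ref{lem:proper}, $F$ is proper. It therefore has a minimizer, which comes from a smooth solution of \eqref{eq:twisted} \cite{Be1,BBEGZ}. The last two terms in \eqref{eq:ric} are semipositive, and their sum is positive near $D$. Hence the solution is unique \cite{BM,Bn}, and Bochner's formula shows that $\Delta+1-\tau$ is invertible. The implicit function theorem gives smoothness in $\tau$.

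Write $\mu=\mu_{\beta,\epsilon}$. Since $F(\mm)\le F(\mu)\le1$, Lemma \ref{lem:proper} bounds $\Ent(\mm|\mu)$ and $E_\beta(\mm)$. Put $\varphi'=\varphi-\sup\varphi$. By \eqref{eq:young} and \eqref{eq:MT},
$$-\cE(\varphi')\le-\int\varphi'\,d\mm\le C.$$
Hence $e^{-\varphi'}$, and with it $d\mm/d\mu$, is bounded in $L^{1+\kappa}(\mu)$. Ko\l odziej's estimate, in the form of \cite[Theorem A]{DGG}, bounds the oscillation of $\varphi$ in terms of $n$, $\kappa$, this norm, and the constants in the second inequality of \eqref{eq:MT}. Since both sides of \eqref{eq:twisted} have mass one, $|\varphi|\le C$.
\end{proof}

The next statement is known for normal crossing divisors \cite{Ti15,Da}; see also \cite{dBS}. We include the proof in our generality.

\begin{proposition}\label{prop:approx}
Fix $\beta$ and take $\tau=0$. As $\epsilon\to0$, the metrics given by \eqref{eq:twisted} converge in $\cR$ to $X_\beta$.
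\end{proposition}

\begin{proof}
The potentials are bounded and $\Ric\ge0$, so the Chern-Lu inequality gives $\omega\ge c(\beta)\omega_0$. The equation then bounds $\omega$ above on compact subsets of $X\setminus D$, and the Evans-Krylov and Schauder estimates apply there. Every limit is a bounded solution of $\MA(\varphi)=e^{-\varphi}\mu^0_\beta$. By properness and \cite{Bn} this solution is unique, and it gives $\beta\omega_\beta$.

Let $B'$ be a subsequential limit in $\cR$. Smooth convergence outside $D$ gives a $1$-Lipschitz, locally isometric, measure preserving embedding of $X\setminus D$ onto an open subset of full measure in $B'$. Let $\chi_j=\zeta(\rho/j)$, where $\zeta$ is a cut-off equal to $1$ on $[-1,0]$ and to $0$ on $(-\infty,-2]$. Integration by parts with $\max(\rho,-2j)$ shows that $\int|\nabla\chi_j|^2d\mm\le C(\beta)/j$. Hence every bounded, locally $1$-Lipschitz function on $X\setminus D$ lies in $W^{1,2}(B')$, and by (R3) it is $1$-Lipschitz on $B'$. Applying this to truncated distance functions shows that the embedding preserves distances.
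\end{proof}

From now on we fix $\epsilon=\epsilon(\beta)\le e^{-1/\beta^2}$ so small that two conditions hold. The space in Proposition \ref{prop:approx} is within $\DD$-distance $\beta$ of $X_\beta$, and $\mu_\beta:=\mu_{\beta,\epsilon}$ is within $\beta$ of $\mu_\beta^0$ in total variation. Lemma \ref{lem:vol} then holds for $\mu_\beta$. Let $X_\beta(\tau,\psi)\in\cR$ be the space given by \eqref{eq:twisted}. For $\tau=0$ it does not depend on $\psi$.

\begin{proposition}\label{prop:length}
$\DD(X_\beta(\tau,\psi),X_\beta)\le\beta+C\sqrt\tau$, with $C$ independent of $\beta,\tau,\psi$.
\end{proposition}

\begin{proof}
Fix $\beta$ and $\psi$. Let $f=\partial_\tau\varphi$, so that $\Delta f=-(1-\tau)f+\varphi-\psi$. Put
$$I(\tau)=E_\beta(\mm_\tau)+\int\psi\,d\mm_\tau=\cE(\varphi)+\int(\psi-\varphi)\,d\mm_\tau .$$
By Proposition \ref{prop:C0}, $|I|\le C$. Since $\partial_\tau\mm_\tau=\Delta f\,\mm_\tau$,
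$$I'(\tau)=\int(\psi-\varphi)\Delta f\,d\mm_\tau=-\int(\Delta f)^2d\mm_\tau+(1-\tau)\int|\nabla f|^2d\mm_\tau .$$
Split $\Hess f=H^++H^-$ into its $J$-invariant and $J$-anti-invariant parts. On a compact \ka\ manifold $\int|H^+|^2=\frac12\int(\Delta f)^2$. So Bochner's formula and \eqref{eq:ric} give $2\int|H^-|^2d\mm_\tau\le-I'(\tau)$. By Cauchy-Schwarz,
\begin{equation}\label{eq:length}
\int_0^\tau\!\!\int_X|H^-|\,d\mm_s\,ds\le C\sqrt\tau .
\end{equation}

We have $\partial_\tau g_\tau=2H^+$. Let $\hat g_\tau$ be the pull-back of $g_\tau$ by the flow of the time-dependent vector field $-\nabla f$. Then $\partial_\tau\hat g_\tau$ is the pull-back of $-2H^-$, which is trace free. Thus all the metrics $\hat g_\tau$ have the same normalized volume $\mm_0$.

Their distance functions $\hat d_\tau(x,y)$ are Lipschitz in $\tau$. Wherever the derivative exists,
$$|\partial_\tau\hat d_\tau(x,y)|\le\tfrac12\int_\gamma|\partial_\tau\hat g_\tau|$$
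for every minimizing geodesic $\gamma$ from $x$ to $y$. The metrics have nonnegative Ricci curvature and bounded diameter. The segment inequality of Cheeger-Colding \cite{CC1} therefore gives
$$\iint|\hat d_\tau-\hat d_0|\,d\mm_0\,d\mm_0\le C\int_0^\tau\!\!\int_X|H^-|\,d\mm_s\,ds .$$
Now use \eqref{eq:length} and the diagonal coupling.
\end{proof}

\section{Collapse of the fibers and convergence of the energy}

All limits in this section are taken along an arbitrary sequence $\beta\to0$. We say that uniformly bounded functions $f_\beta$ on $X$ \emph{converge to $F$ on $\Sigma$} if
$$\|f_\beta-F\circ\Log_\beta\|_{L^2(\mu_\beta)}\to0.$$
We say that probability measures $\nu_\beta\le C\mu_\beta$ \emph{converge to $\nu$} if $(\Log_\beta)_*\nu_\beta\to\nu$ weakly. By Lemma \ref{lem:vol}, every such sequence of measures subconverges to a probability measure $\nu\le C\mu_\infty$. If both convergences hold, then $\int f_\beta\,d\nu_\beta\to\int F\,d\nu$.

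The use of intersection numbers in the next lemma is borrowed from Li-Tosatti \cite{LT}.

\begin{lemma}\label{lem:collapse}
For each $\beta$ let $\omega$ be a \ka\ form cohomologous to $\theta_\beta$, with normalized volume $\mm_\beta$.
\begin{enumerate}
\item Let $f_\beta$ be uniformly bounded. Suppose that they are either uniformly Lipschitz for these metrics, or smooth and $\theta_\beta$-psh. Then a subsequence converges on $\Sigma$ to some $F\in W^{1,2}_{loc}(\Sigma)$, and converges to $F(y)$ weakly in $W^{1,2}$ on each box.
\item If $h\in C_c^\infty(\Sigma)$, then $h\circ\Log_\beta$ is bounded in $W^{1,2}(X,\omega,\mm_\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega_Y$ be a \ka\ form on $Y$ and let $R_r$ be the curvature of the norm $|s_r|$. We have
$$dd^c|s_r|^{2\beta}=e^{-x_r}(dx_r\wedge d^cx_r-\beta R_r).$$
So for a large fixed $C_0$,
$$\hat\omega:=C_0\beta\omega_Y+dd^c\sum_{b_r=1}|s_r|^{2\beta}\ \ge\ \beta\omega_Y+\sum_{b_r=1}e^{-x_r}dx_r\wedge d^cx_r .$$
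This current has bounded potentials, so its intersection numbers are cohomological:
\begin{equation}\label{eq:mass}
\int\omega\wedge\hat\omega^{n-1}=\int\theta_\beta\wedge\hat\omega^{n-1}\le C\beta^n,\qquad\int\hat\omega\wedge\omega^{n-1}\le C\beta^n .
\end{equation}

For (2), note that $dh\wedge d^ch\le C\hat\omega$ on $X\setminus D$, where $h$ stands for $h\circ\Log_\beta$. The second bound in \eqref{eq:mass} then controls the Dirichlet integral. Since $D$ has zero capacity, $h$ lies in $W^{1,2}(X)$.

For (1), we claim that $\int df_\beta\wedge d^cf_\beta\wedge\hat\omega^{n-1}\le C\beta^n$. In the Lipschitz case this follows from $df_\beta\wedge d^cf_\beta\le C\omega$ and \eqref{eq:mass}. In the psh case it follows from \eqref{eq:mass} by integration by parts. On a box $Q$, the metric $\hat\omega$ is uniformly equivalent to $|dy|^2+\beta^2|d\vartheta|^2+\beta|dw|^2$. Therefore
$$\int_Q\big(|\partial_yf_\beta|^2+\beta^{-2}|\partial_\vartheta f_\beta|^2+\beta^{-1}|\partial_wf_\beta|^2\big)\,dy\,d\vartheta\,dw\le C_Q .$$
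By Rellich's theorem a subsequence converges, strongly in $L^2(Q)$ and weakly in $W^{1,2}(Q)$, to a function of $y$ alone. The limits agree on overlapping boxes, and $Z^\circ$ is connected, so they define a single function $F$ on $\Sigma$. A diagonal argument and Lemma \ref{lem:vol} finish the proof.
\end{proof}

For $0\ne\sigma\in H^0(X,-kK_X)$ put $T_\sigma(x)=-v_x(\sigma)/k$. This is a continuous function on $\Sigma$.

\begin{lemma}\label{lem:trop}
If $\sigma_\beta\to\sigma\ne0$ in $H^0(X,-kK_X)$, then the negative part of
$$\tfrac\beta k\log|\sigma_\beta|^2-T_\sigma\circ\Log_\beta$$
tends to zero in $\mu_\beta$-measure. If $\sigma_\beta=\sigma$, the whole expression does.
\end{lemma}

\begin{proof}
It suffices to work on a box. Expand $\sigma_\beta=\sum_a\sigma_{\beta,a}(w)z^a$, and recall that $v_y(\sigma)=\min\{\langle a,y\rangle:\sigma_a\not\equiv0\}$. For a large fixed $R$, the terms with $|a|>R$ have sum $O(e^{-cR/\beta})$. This is negligible compared with $e^{-v_y(\sigma)/2\beta}$, uniformly for $y\in K$.

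For each $y$, the sum of the remaining terms lies in a fixed finite-dimensional space of real analytic functions of $(\vartheta,w)$. By Parseval's identity in $\vartheta$, its $L^2$ norm is at least $c\,e^{-v_y(\sigma)/2\beta}$. If $\sigma_\beta=\sigma$, its supremum is at most $Ce^{-v_y(\sigma)/2\beta}$. By compactness, for unit vectors $P$ in this space the measure of $\{|P|<\delta\}$ tends to zero uniformly as $\delta\to0$. The lemma follows.
\end{proof}

For sections $\sigma_j\in H^0(X,-kK_X)$ without common zero and real numbers $\lambda_j$, put
\begin{equation}\label{eq:FS}
\psi_\beta^{\sigma,\lambda}=\frac\beta k\log\sum_je^{k\lambda_j/\beta}|\sigma_j|^2,\qquad\Psi^{\sigma,\lambda}=\max_j(\lambda_j+T_{\sigma_j}).
\end{equation}
The functions $\psi^{\sigma,\lambda}_\beta$ are smooth, $\theta_\beta$-psh and uniformly bounded. By Lemma \ref{lem:trop} they converge on $\Sigma$ to $\Psi^{\sigma,\lambda}$.

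\begin{proposition}\label{prop:energy}
If $\nu_\beta\le C\mu_\beta$ converges to $\nu$, then the limit \eqref{eq:Einf} exists and $E_\beta(\nu_\beta)\to E_\infty(\nu)$.
\end{proposition}

\begin{proof}
We first reduce to a fixed level $k$. Let $\sigma$ run over the $L^2(\omega_0^n)$-orthonormal bases of $H^0(X,-kK_X)$. For a Bergman potential $\phi=\psi_1^{\sigma,\lambda}$ put $\cE_k(\phi)=\frac1N\sum\lambda_j$, and define
$$E_{\beta,k}(\nu')=\sup_{\sigma,\lambda}\Big(\frac1N\sum_j\lambda_j-\int\psi_\beta^{\sigma,\lambda}d\nu'\Big)=\beta E_{1,k}(\nu').$$
Given $\eta>0$, Zhang \cite[Section 4]{Zh} proves the following for all large divisible $k$.
\begin{itemize}
\item For each \ka\ potential $\phi$ of $\omega_0$ with $\sup\phi=0$, there is a Bergman potential $\phi_k$ with $\cE(\phi)\le\cE_k(\phi_k)$ and $\int e^{k(\phi_k-(1-\eta)\phi)}\omega_0^n=N$.
\item Each Bergman potential $\phi$ with $\sup\phi=0$ satisfies $\cE_k(\phi)\le(1-\eta)\cE(\phi)+\eta$.
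\end{itemize}
By \eqref{eq:young} and Tian's estimate we have, in both cases,
$$-\int\phi\,d\nu'\le C(\Ent(\nu'|dV)+1).$$
In the first case \eqref{eq:young} also gives
$$\int(\phi_k-(1-\eta)\phi)\,d\nu'\le k^{-1}\Ent(\nu'|dV)+C_k.$$
Combining these inequalities,
$$|E_{\omega_0}(\nu')-E_{1,k}(\nu')|\le C(\eta+k^{-1})\Ent(\nu'|dV)+C_k .$$
Now $\log(d\nu_\beta/dV)\le C-\rho$. Also $\int(-\beta\rho)\,d\nu_\beta\le C$, by \eqref{eq:MT} applied to $\beta\rho$. Hence $\Ent(\nu_\beta|dV)\le C/\beta$, and
\begin{equation}\label{eq:quant}
\limsup_{\beta\to0}|E_\beta(\nu_\beta)-E_{\beta,k}(\nu_\beta)|\le C(\eta+k^{-1}).
\end{equation}

Next we show that, for fixed $k$,
\begin{equation}\label{eq:level}
E_{\beta,k}(\nu_\beta)\longrightarrow\sup_{\sigma,\lambda}\Big(\frac1N\sum_j\lambda_j-\int\Psi^{\sigma,\lambda}d\nu\Big).
\end{equation}
Testing with a fixed pair $(\sigma,\lambda)$ gives the lower bound. For the upper bound take almost maximizers $(\sigma^\beta,\lambda^\beta)$, normalized by $\max_j\lambda_j^\beta=0$. By \eqref{eq:MT}, $\int\frac\beta k\log|\sigma_j^\beta|^2d\nu_\beta\ge-C$ for every $j$. So the value at $(\sigma^\beta,\lambda^\beta)$ is at most $\frac1N\sum\lambda_j^\beta+C$. Since $E_{\beta,k}(\nu_\beta)$ is bounded below, $\lambda^\beta$ is bounded. Pass to a subsequence with $(\sigma^\beta,\lambda^\beta)\to(\sigma,\lambda)$. The functions $\psi_\beta^{\sigma^\beta,\lambda^\beta}$ are uniformly bounded, so Lemma \ref{lem:trop} gives
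$$\liminf\int\psi_\beta^{\sigma^\beta,\lambda^\beta}d\nu_\beta\ge\int\Psi^{\sigma,\lambda}d\nu.$$
This proves \eqref{eq:level}.

The supremum in \eqref{eq:level} is unchanged if all bases are allowed. Indeed, Gram-Schmidt orthonormalization in order of decreasing $\lambda_j$ does not change $\Psi^{\sigma,\lambda}$. The proposition now follows from \eqref{eq:quant} and \eqref{eq:level}.
\end{proof}

Every probability measure $\nu=b\mu_\infty$ with $b$ bounded arises in this way. We may take for $\nu_\beta$ the normalization of $(b\circ\Log_\beta)\mu_\beta$. By Lemma \ref{lem:vol} this choice also satisfies
\begin{equation}\label{eq:recovery}
\Ent(\nu_\beta|\mu_\beta)\to\Ent(\nu|\mu_\infty).
\end{equation}

\section{The energy determines the limit space}

The point of the following lemma is that its error term does not depend on a lower volume bound. The bound for the Monge-Amp\`ere measure of an envelope that we use is due to Berman \cite{Be2}.

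\begin{lemma}\label{lem:second}
Let $\omega$ be a \ka\ form on $X$ with $\Ric(\omega)\ge\omega/2$ and normalized volume $\mm$. Let $f$ be smooth, with $|f|\le1$ and $\int f\,d\mm=0$. There are $a,C>0$, depending only on $n$, such that for $|t|\le\frac12$
$$\Big|E_\omega((1+tf)\mm)-\frac{t^2}2\langle f,Gf\rangle\Big|\le C|t|^{2+a}.$$
\end{lemma}

\begin{proof}
The Ricci bound gives a Sobolev inequality $\|\chi\|_q\le C\|\nabla\chi\|_2$ for functions of mean zero, with $q=q(n)>2$ and norms taken with respect to $\mm$. Put $h=-Gf$, so that $\Delta h=f$. Moser iteration gives $|h|\le C$. Write $\nu_t=(1+tf)\mm$ and $\Gamma=\langle f,Gf\rangle=-\int hf\,d\mm$.

Let $\chi_t$ be the largest $\omega$-psh function below $th$, and let $\nu'_t=\MA(\chi_t)$. By \cite{Be2}, $\nu_t'$ is the restriction of $(\omega+t\,dd^ch)^n/\int\omega^n$ to the contact set $\{\chi_t=th\}$. On that set $\omega+t\,dd^ch\ge0$. By the inequality of arithmetic and geometric means,
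$$\nu'_t\le(1+tf/n)^n\,\mm\le(1+tf+t^2)\,\mm .$$
Hence $\varsigma_t:=\nu_t+t^2\mm-\nu'_t$ is a positive measure of mass $t^2$, with $\varsigma_t\le2\mm$. It follows that
$$\int h\,d\nu'_t=-t\Gamma+O(t^2).$$
By \cite{BB} the left side is $\frac d{dt}\cE(\chi_t)$. So $\cE(\chi_t)=-\frac{t^2}2\Gamma+O(|t|^3)$, and
$$E_\omega(\nu_t)\ge\cE(\chi_t)-t\int h\,d\nu_t=\frac{t^2}2\Gamma+O(|t|^3).$$

For the upper bound, solve $\MA(\chi)=\nu_t$ with $\int\chi\,d\mm=0$. Concavity of $\cE$ gives
$$\cE(\chi)\le\cE(\chi_t)+\int(\chi-\chi_t)\,d\nu_t'.$$
Since $\chi_t=th$ on the support of $\nu'_t$,
\begin{align*}
E_\omega(\nu_t)&\le\cE(\chi_t)-t\int h\,d\nu'_t+\int\chi\,d(\nu_t'-\nu_t)\\
&=\frac{t^2}2\Gamma+O(|t|^3)-\int\chi\,d\varsigma_t .
\end{align*}
Integration by parts gives
$$\|\nabla\chi\|_2^2\le n\int\chi\,d(\mm-\nu_t)\le C|t|\,\|\nabla\chi\|_2,$$
so $\|\chi\|_q\le C|t|$. The density of $\varsigma_t$ has $L^{q/(q-1)}$ norm at most $C|t|^{2-2/q}$. The last integral is therefore $O(|t|^{3-2/q})$, and we can take $a=1-2/q$.
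\end{proof}

\begin{proposition}\label{prop:identify}
Consider spaces $X_\beta(\tau,\psi_\beta)$ along a sequence $\beta\to0$. Suppose that they converge to $(B,d,\mm)\in\cR$ and that their measures $\mm_\beta$ converge to $\nu$ on $\Sigma$. After passing to a subsequence, there is an isomorphism modulo null sets $\Theta:(\Sigma,\nu)\to(B,\mm)$ with the following properties.
\begin{enumerate}
\item Uniformly bounded functions $f_\beta$ converge in $L^2$ to $f$ on $B$ if and only if they converge to $f\circ\Theta$ on $\Sigma$.
\item Every $h\in C^\infty_c(\Sigma)$ equals $f\circ\Theta$ for some $f\in W^{1,2}(B)$.
\item Formula \eqref{eq:green} holds.
\end{enumerate}
Consequently $(B,d,\mm)$ is determined by $\nu$ up to isomorphism.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:C0}, the $L^2$ norms for $\mm_\beta$ and $\mu_\beta$ are uniformly equivalent. A Lipschitz function $f$ on $B$ is a uniform limit of functions $f_\beta$ with the same Lipschitz constant. Apply Lemma \ref{lem:collapse}(1) to a countable dense set of such $f$, and pass to a diagonal subsequence. Then, for every $f\in C(B)$, uniform approximations $f_\beta$ of $f$ converge on $\Sigma$ to a function $Sf$.

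The map $S:C(B)\to L^\infty(\Sigma)$ is a unital algebra homomorphism, and $\int Sf\,d\nu=\int f\,d\mm$. Hence $Sf=f\circ\Theta$ for a measure preserving map $\Theta$, and $S$ extends to an isometry of $L^2(B,\mm)$ into $L^2(\Sigma,\nu)$. Approximating by continuous functions gives (1).

Let $h\in C_c^\infty(\Sigma)$. By Lemma \ref{lem:collapse}(2) and (R2), the functions $h\circ\Log_\beta$ subconverge to some $f\in W^{1,2}(B)$. By (1), $Sf=h$. This proves (2). It also shows that $S$ is onto, so $\Theta$ is an isomorphism modulo null sets.

For (3), let $f$ have mean zero and $|f|\le\frac12$, and put $h=f\circ\Theta$. Choose smooth $f_\beta\to f$ with $|f_\beta|\le1$ and $\int f_\beta\,d\mm_\beta=0$. Second differences of $E_\beta$ do not depend on the reference form in the class. So Lemma \ref{lem:second} gives
\begin{multline*}
E_\beta((1+tf_\beta)\mm_\beta)+E_\beta((1-tf_\beta)\mm_\beta)-2E_\beta(\mm_\beta)\\
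=t^2\langle f_\beta,Gf_\beta\rangle+O(|t|^{2+a}),
\end{multline*}
uniformly in $\beta$. The measures $(1\pm tf_\beta)\mm_\beta$ converge to $(1\pm th)\nu$. Let $\beta\to0$, using Proposition \ref{prop:energy} and (R2), and then let $t\to0$. This gives \eqref{eq:green}.

Finally, two limits with the same $\nu$ are related by an isomorphism of measure spaces that intertwines their Green operators. It preserves the Dirichlet forms, so by (R3) it is induced by an isometry.
\end{proof}

\section{Proofs of Theorems \ref{mainthm} and \ref{thm:structure}}

\subsection*{Existence of the limit}
Consider the functions $\Psi^{\sigma,\lambda}$ of \eqref{eq:FS}, for all $k$ and all rational $\lambda$. They are bounded and continuous, and the rational constants are among them. Taking powers and products of sections shows that the family is closed under maxima and averages. It separates the points of $\Sigma$, because distinct valuations differ on some ratio of sections.

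Choose a countable subfamily with the same properties. The rational span of this subfamily is a lattice that contains the rational constants and generates the Borel $\sigma$-algebra. So a probability measure on $\Sigma$ is determined by the integrals of these functions. After multiplying by small positive constants, we obtain twists $\psi_{i,\beta}$, $i\ge1$, which converge on $\Sigma$ to functions $\Psi_i$ whose integrals determine probability measures.

\begin{proposition}\label{prop:generic}
For each $\tau\in(0,\frac12]$ there are twists $\psi_\beta$ such that $X_\beta(\tau,\psi_\beta)$ converges in $\cR$ as $\beta\to0$.
\end{proposition}

\begin{proof}
For $a\in[0,1]^{\mathbb N}$, the function
$$\psi_\beta^a=\sum_{i\le1/\beta}2^{-i}a_i\psi_{i,\beta}$$
is a twist. It converges on $\Sigma$ to $\Psi^a=\sum2^{-i}a_i\Psi_i$. Let $\mathcal V_\beta(a)$ be the minimum of \eqref{eq:F} for this twist, and let $\mm_\beta^a$ be the minimizer. For $\nu$ with bounded density relative to $\mu_\infty$ put
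$$F^a_\infty(\nu)=\Ent(\nu|\mu_\infty)-(1-\tau)E_\infty(\nu)+\tau\int\Psi^ad\nu,$$
and let $\mathcal V(a)=\inf F_\infty^a$.

By Proposition \ref{prop:energy} and \eqref{eq:recovery}, $\limsup\mathcal V_\beta(a)\le\mathcal V(a)$. Conversely, suppose that $\mm^a_\beta\to\nu$ along a sequence. Relative entropy decreases under push-forward and is lower semicontinuous. With Proposition \ref{prop:energy}, this gives $F^a_\infty(\nu)\le\liminf\mathcal V_\beta(a)$ along that sequence. Hence $\mathcal V_\beta(a)\to\mathcal V(a)$, and every limit $\nu$ of the measures $\mm^a_\beta$ minimizes $F_\infty^a$.

The function $\mathcal V$ is finite, concave and continuous on the cube. By Fubini's theorem there is a point $a\in(0,1)^{\mathbb N}$ at which all its partial derivatives exist. If $\nu$ minimizes $F_\infty^a$, then
$$\mathcal V(a+te_i)\le\mathcal V(a)+t\,\tau2^{-i}\int\Psi_i\,d\nu$$
for all small $t$ of either sign. So $\tau2^{-i}\int\Psi_i\,d\nu=\partial_i\mathcal V(a)$ for every $i$, and the minimizer is unique. Thus the measures $\mm^a_\beta$ converge as $\beta\to0$. By Proposition \ref{prop:identify}, the family $X_\beta(\tau,\psi_\beta^a)$ has only one limit point in the compact space $\cR$.
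\end{proof}

Propositions \ref{prop:length} and \ref{prop:generic} give
$$\limsup_{\beta,\beta'\to0}\DD(X_\beta,X_{\beta'})\le C\sqrt\tau$$
for every $\tau\in(0,\frac12]$. So the family $X_\beta$ is Cauchy, and by (R1) it converges to a space $(B,d,\mm)$. This is the first assertion of Theorem \ref{mainthm}.

\subsection*{Proof of Theorem \ref{thm:structure}}
Take $\tau=0$, with solutions $\varphi_\beta$ and smooth metrics $g_\beta$. These spaces converge to $B$. By Lemma \ref{lem:collapse}(1), $\varphi_\beta$ converges on $\Sigma$ to a bounded function $\Phi$ along some sequence. Put $u=\Phi+A$. Then $\mm_\beta=e^{-\varphi_\beta}\mu_\beta$ converges to $\nu=e^{-u}dx$. The second paragraph of the proof of Proposition \ref{prop:generic} also applies when $\tau=0$, and it gives (1). Proposition \ref{prop:identify} gives (2) and (3), except for the H\"older continuity.

On a box, $g_\beta$ has the local potential $U_\beta=\varphi_\beta+\beta\phi_0$, where $\phi_0$ is a smooth local potential of $p^*\omega_0$. For $\xi\in\R^m$ let $\partial_\xi=\sum\xi_r\partial/\partial y_r$. Then
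$$g_\beta(\partial_\xi,\partial_\xi)=\partial_\xi^2U_\beta+(J\partial_\xi)^2U_\beta .$$
The last term has zero average in $\vartheta$. So the average of $U_\beta$ over $(\vartheta,w)$ is convex in $y$, and it converges to $\Phi$. Therefore $u$ is convex on each cone. Since $A$ is linear, we also obtain the weak convergence of measures in $y$
\begin{equation}\label{eq:hess}
\operatorname{average}_{\vartheta,w}\ g_\beta(\partial_\xi,\partial_\xi)\ \rightharpoonup\ \partial_\xi^2u .
\end{equation}

Let $f$ be $1$-Lipschitz on $B$, let $f_\beta$ be $1$-Lipschitz approximations, and put $F=f\circ\Theta$. Then $(\partial_\xi f_\beta)^2\le g_\beta(\partial_\xi,\partial_\xi)$. By Lemma \ref{lem:collapse}(1), lower semicontinuity and \eqref{eq:hess},
$$|dF|^2\le\sum_r\partial_r^2u$$
as measures. Since $u$ is locally Lipschitz, the right side has mass $O(s^{m-1})$ on balls of radius $s$, locally uniformly. By Morrey's growth theorem, $F$ is locally H\"older continuous with exponent $1/2$, with constants independent of $f$. Apply this to the distance functions from a countable dense subset of $B$. It follows that $\Theta$ agrees almost everywhere with a locally $\frac12$-H\"older map. This proves Theorem \ref{thm:structure}. \qed

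\subsection*{The dimension}
By (R4) it remains to show that the cotangent bundle of $B$ has rank $m$. Let $f$ be a finite linear combination of eigenfunctions of $B$. Let $f_\beta\to f$ be the corresponding combinations for $g_\beta$, and put $F=f\circ\Theta$.

Bochner's formula bounds $\Hess f_\beta$ in $L^2$. So $|\nabla f_\beta|^2$ is bounded in $L^\infty\cap W^{1,2}$, and it subconverges in $L^2$. The limit is $|\nabla f|^2$, as one sees by testing the identity
$$|\nabla f_\beta|^2=\tfrac12\Delta f_\beta^2-f_\beta\Delta f_\beta$$
against eigenfunctions. By Proposition \ref{prop:identify}(1), $|\nabla f_\beta|^2$ converges on $\Sigma$ to $|\nabla f|^2\circ\Theta$.

On a box we have
$$2\,\partial_\xi f_\beta\le|\nabla f_\beta|^2+g_\beta(\partial_\xi,\partial_\xi).$$
Average over $(\vartheta,w)$, pass to the limit with \eqref{eq:hess}, and take absolutely continuous parts. Almost everywhere on $\Sigma$ we get
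\begin{equation}\label{eq:dual}
2\,\partial_\xi F\le|\nabla f|^2\circ\Theta+D^2u(\xi,\xi)\qquad\text{for all }\xi\in\R^m,
\end{equation}
where $D^2u\in L^1_{loc}$ is the Alexandrov Hessian. Hence
$$|dF|^2\le\tr(D^2u)\,|\nabla f|^2\circ\Theta.$$

Such functions $f$ are dense in $W^{1,2}(B)$. So this inequality extends to all $f\in W^{1,2}(B)$, with $F\in W^{1,1}_{loc}(\Sigma)$. For almost every $x$, the rule $df\mapsto dF$ therefore defines a linear map from the cotangent space of $B$ at $\Theta(x)$ to $\R^m$.

Fix a compact cube $K\subset\Sigma_Z$. By Proposition \ref{prop:identify}(2) there are $\bar x_r\in W^{1,2}(B)$ with $\bar x_r\circ\Theta=x_r$ on $K$, for $r\in J_Z$. Their differentials are sent to a basis of $\R^m$. So the rank is at least $m$.

Conversely, let $f\in W^{1,2}(B)$. By the Lusin property of Sobolev functions, $F$ agrees with a function $H\in C^1_c(\R^m)$ on a subset $K'\subset K$ whose complement in $K$ has arbitrarily small measure. Then $f=H(\bar x)$ almost everywhere on $\Theta(K')$. By locality and the chain rule, $df$ lies in the span of the $d\bar x_r$ almost everywhere on $\Theta(K')$. So the rank is at most $m$. This completes the proof of Theorem \ref{mainthm}. \qed

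\section{Further discussions}

Inequality \eqref{eq:dual} says that, in the coordinates of $\Sigma$, the measurable Riemannian metric of $B$ is at most the Hessian metric $D^2u$. We expect equality. We also expect $\Theta$ to extend to a homeomorphism from the whole cone over the dual complex onto a dense open subset of $B$. Neither statement is proved here.

Theorem \ref{mainthm} concerns the scale of the diameter. At smaller scales one expects complete Calabi-Yau spaces to appear, as the Tian-Yau space does in \cite{BG}, and our method says nothing about them. It would also be interesting to treat pairs with holomorphic vector fields, where the bound for $I(\tau)$ in Proposition \ref{prop:length} would have to come from properness modulo automorphisms.

\end{document}
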